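\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\def\R{\mathbb{R}}
\def\M{\mathcal{M}}
\def\F{\mathcal{F}}
\def\ee{\mathrm{e}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\title[Ancient trombones in every dimension]{Ancient trombones in every dimension and the collapsing limit of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that any finite family of Grim hyperplanes in a stack of adjacent slabs which satisfies an explicit angle condition is the backward limit of an ancient solution to mean curvature flow. The solutions are Brakke flows in general, and smooth complete graphs when the hyperplanes face alternately into two complementary half-spaces. We also show that every compact mean curvature flow in a thin slab is governed, in the limit, by a crystalline flow.
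\end{abstract}

\maketitle

\section{Introduction}

A family $\{M_t\}_{t\in I}$ of hypersurfaces of $\R^{n+1}$ \emph{evolves by mean curvature flow} if its normal velocity is its mean curvature vector. It is \emph{ancient} if $I=(-\infty,t_0)$. We write points of $\R^{n+1}$ as $X=(x,z)\in\R^n\times\R$, and call a set $\R^n\times J$, with $J$ a bounded open interval, a \emph{slab}. The \emph{blow-down} of an ancient solution is the limit of $\{\lambda M_{\lambda^{-2}t}\}$ as $\lambda\to0$, and its \emph{entropy} is the supremum of its Gaussian areas over all centres, scales and times.

Here are some ancient solutions which lie in slabs.
\begin{itemize}
\item[--] The \emph{Grim hyperplanes} $\{\cos vz=\ee^{v(e\cdot x+vt)}\}$, where $e\in S^{n-1}$. They have width $\pi/v$ and velocity $-ve$.
\item[--] The \emph{ancient pancake} \cite{BLT3,Wa}, and the convex solutions which come out of regular polytopes and simplices \cite{BLT2}.
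\item[--] For $n=1$, the \emph{trombones} \cite{AY}, which consist of Grim Reapers in adjacent strips joined along their common asymptotes.
\item[--] For $n=2$, the translating \emph{pitchforks} \cite{HMW}, in which two Grim planes in adjacent slabs meet at an angle.
\end{itemize}

We will prove that Grim hyperplanes can be joined in far greater generality. Let $n\ge2$. A \emph{configuration} consists of heights $c_0<\dots<c_m$, nonempty finite sets $E_1,\dots,E_m\subset S^{n-1}$, and numbers $b_{j,e}$ for $e\in E_j$. Put $c_{-1}:=-\infty$, $c_{m+1}:=\infty$ and $I_j:=(c_{j-1},c_j)$. For $1\le j\le m$, let $z_j$ be the midpoint of $I_j$ and set
\[
v_j:=\frac{\pi}{|I_j|}\,,\qquad \ell_{j,e}(x,t):=e\cdot x+v_jt+b_{j,e}\,.
\]
The Grim hyperplanes of the configuration are the boundaries of the regions
\[
G_{j,e}(t):=\big\{(x,z)\in\R^n\times I_j:\ \ell_{j,e}(x,t)<v_j^{-1}\log\cos v_j(z-z_j)\big\}\,.
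\]
The configuration is \emph{admissible} if
\begin{equation}\label{eq:angle}
e\cdot e'<\min\Big\{\frac{v_j}{v_{j+1}},\frac{v_{j+1}}{v_j}\Big\}\quad\text{whenever } e\in E_j\text{ and } e'\in E_{j+1}\,.
\end{equation}

By a \emph{weak solution} we mean a unit-regular integral Brakke flow together with a splitting of the complement of its spacetime support into two disjoint open sets $\Omega^0$ and $\Omega^1$, the \emph{phases}. Phases are indexed modulo two. An ancient weak solution \emph{emerges from} the configuration if the following hold.
\begin{itemize}
\item[(a)] $\{z\le c_0\}\subset\Omega^0_t$ and $\{z\ge c_m\}\subset\Omega^{m+1}_t$ for all $t$.
\item[(b)] If $v<v_j$ and $J\subset I_j$ is compact, then $\{|x|\le v|t|\}\times J\subset\Omega^j_t$ for $t\ll0$.
\item[(c)] Let $e\in E_j$. Each compact subset of $G_{j,e}(0)$ lies in $\Omega^j_t+v_jte$ for $t\ll0$. Each compact subset of $\big(\R^n\times(c_{j-2},c_{j+1})\big)\setminus\overline{G_{j,e}(0)}$ lies in $\Omega^{j+1}_t+v_jte$ for $t\ll0$.
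\end{itemize}
Thus the solution has sheets at the heights $c_0,\dots,c_m$, and in each direction $e\in E_j$ the sheets at $c_{j-1}$ and $c_j$ are joined by the prescribed Grim hyperplane.

\begin{theorem}\label{thm:main}
An ancient weak solution emerges from every admissible configuration. Its entropy is $m+1$, and its rescalings converge smoothly to a blow-down which is a hyperplane of multiplicity $m+1$.

Suppose in addition that there is $\omega\in S^{n-1}$ such that
\begin{equation}\label{eq:graph}
(-1)^je\cdot\omega>0\quad\text{for all $j$ and all $e\in E_j$}\,.
\end{equation}
Then the solution can be taken to be smooth and properly embedded, and each of its timeslices to be a graph in the direction $\omega$.
\end{theorem}

No symmetry is assumed, and the widths, the offsets $b_{j,e}$ and the number of hyperplanes are arbitrary. The solutions split off no line if $\bigcup_jE_j$ spans $\R^n$. They do not translate unless the equations $V\cdot e=-v_j$, $e\in E_j$, have a common solution $V$. The angle condition is sharp in two basic cases.

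\begin{theorem}\label{thm:sharp}
If the slabs have equal widths, then an ancient weak solution emerges from a configuration if and only if the configuration is admissible. If $m=2$ and the widths are arbitrary, then the weak form of the inequality \eqref{eq:angle} is necessary.
\end{theorem}

The convex ancient solutions in the plane were classified by Daskalopoulos, Hamilton and \v Se\v sum \cite{DHS}, X.-J.~Wang \cite{Wa}, and Bourni, Langford and Tinaglia \cite{BLT1}. Choi, Seo, Su and Zhao \cite{CSSZ} recently showed that the only other embedded examples of finite entropy are the graphical trombones of Angenent and You. In higher dimensions, the solutions with a cylindrical blow-down have been classified by Bamler and Lai \cite{BL}. For solutions in slabs, Huisken and Sinestrari \cite{HS} suggested gluing translators as $t\to-\infty$. This was carried out for a single slab and special polytopes in \cite{BLT2}, by arguments which rely on convexity. Mramor and Yudowitz \cite{MY} joined two rotationally symmetric pancakes by a neck. Our interest is in the case $m\ge2$ of Theorem \ref{thm:main}, which is the higher dimensional counterpart of \cite{AY}. The new difficulty is that edges in adjacent slabs now run into each other at all times, so the Grim hyperplanes do not form an approximate solution.

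Condition \eqref{eq:angle} reflects the large scale law that the edge of a layer of thickness $h$ recedes with speed $\pi/h$. Our last result shows that this law governs arbitrary compact flows in a thin slab, with no assumption on convexity, entropy or regularity.

\begin{theorem}\label{thm:limit}
Let $n\ge1$ and let $u_0:\R^{n+1}\to\R$ be continuous with compact support. Let $u^\epsilon$ solve the level set equation of mean curvature flow with $u^\epsilon(x,z,0)=u_0(x,z/\epsilon)$. As $\epsilon\to0$, the functions $u^\epsilon(x,\epsilon z,\epsilon t)$ converge locally uniformly to the unique viscosity solution, with bounded spatial support and initial value $u_0$, of
\begin{equation}\label{eq:crystal}
U_t=\frac\pi2\,|D_xU|\,\partial_z(\sgn U_z)\,.
\end{equation}
\end{theorem}

Equation \eqref{eq:crystal} is interpreted in Section \ref{sec:limit}. It is a crystalline curvature flow whose Wulff shape is a vertical segment. For graphs in the plane, the statement is the familiar convergence of curve shortening flow to total variation flow. Crystalline flows are known to be limits of smooth anisotropic flows \cite{CMNP,GG,GP}, but those results concern nondegenerate anisotropies.

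We do not obtain a classification in the spirit of \cite{BLT1,CSSZ}. In particular, we do not prove that a solution is determined by its configuration. Without \eqref{eq:graph}, we also do not exclude singularities.

In Section \ref{sec:barriers}, we construct barriers which determine the position of each Grim hyperplane but leave the solution free where the edges meet. In Sections \ref{sec:general} and \ref{sec:graph}, we use them to prove Theorem \ref{thm:main}. Theorem \ref{thm:sharp} is proved in Section \ref{sec:angle}. The final section, which is independent of the others, contains the proof of Theorem \ref{thm:limit}.

\section{The barriers}\label{sec:barriers}

In this section, $\M$ is a closed subset of $\R^{n+1}\times[s,t_0]$ which, for $t>s$, is the support of an integral Brakke flow. Its timeslices are denoted by $\M_t$. Write
\[
\F[\phi]:=\Delta\phi-\frac{D^2\phi(D\phi,D\phi)}{|D\phi|^2}\,.
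\]
We use the avoidance principle in the following form \cite{HW2,Il}. If a continuously moving compact set is disjoint from $\M$ at time $s$, then it can meet $\M$ for the first time only at boundary points. If, near such a point, the set is $\{\phi\le0\}$ with $\phi$ smooth and $D\phi\ne0$, then $\phi_t\le\F[\phi]$ at that point.

We round off corners by logarithms of exponential sums, as is done for forced mean curvature flow in \cite{MRR}. Given $\lambda>0$ and finitely many functions $\ell_a=\xi_a\cdot x+\beta_a(t)$ with $|\xi_a|\le1$, define their \emph{soft maximum} and their \emph{weights} by
\[
\Psi:=\lambda^{-1}\log\sum_a\ee^{\lambda\ell_a}\,,\qquad w_a:=\ee^{\lambda(\ell_a-\Psi)}\,.
\]
Then $\Psi$ is convex in $x$ and $\max\ell_a\le\Psi\le\max\ell_a+C$. The weights sum to one, and
\[
\Psi_t=\sum_aw_a\beta_a'\,,\qquad D\Psi=\sum_aw_a\xi_a\,,\qquad\Delta\Psi=\frac\lambda2\sum_{a,b}w_aw_b|\xi_a-\xi_b|^2\,.
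\]
In particular,
\begin{equation}\label{eq:soft}
\Delta\Psi\le\lambda(1-|D\Psi|^2)\qquad\text{and}\qquad\Delta\Psi\le2\lambda\sum_{a\ne b}w_aw_b\,.
\end{equation}

Fix an admissible configuration and put $v_*:=\min_j v_j$. Choose a finite set $E_*\subset S^{n-1}\setminus\bigcup_jE_j$ whose convex hull contains the origin in its interior. Choose $\gamma\in(\frac12,1]$ so that $\gamma|e+e'|\le1$ for all distinct $e,e'\in E_j\cup E_*$ and all $j$. By \eqref{eq:angle}, there is $\eta\in(0,v_*/2]$ such that
\begin{equation}\label{eq:eta}
v_i-v\,e\cdot e'\ge2\eta\quad\text{if }|i-j|=1,\ e\in E_j,\ e'\in E_i\text{ and }0\le v\le v_j\,.
\end{equation}
Set $\lambda:=\min\{(2\gamma-1)v_*/10,\ \eta/4\}$. The time $t_0<0$ will be taken sufficiently negative, depending only on these data.

We begin with barriers which stop the edges from receding too quickly. For $1\le j\le m$, let $\Psi_j$ be the soft maximum of the functions $\ell_{j,e}$, $e\in E_j$, and the functions $\gamma(\ell_{j,e}+\ell_{j,e'})$, one for each ordered pair of distinct $e,e'\in E_j$. Define the \emph{cap}
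\[
K_j(t):=\big\{(x,z)\in\R^n\times I_j:\ \Psi_j(x,t)<v_j^{-1}\log\cos v_j(z-z_j)\big\}\,.
\]
It is convex, it shrinks as $t$ increases, and it lies in each $G_{j,e}(t)$. Since $2\gamma>1$,
\begin{equation}\label{eq:capsize}
\Psi_j\le\max_{e\in E_j}\ell_{j,e}+C\quad\text{wherever }\max_{e\in E_j}\ell_{j,e}\le0\,.
\end{equation}
For $j=0$ and $j=m+1$, let $K_j(t)$ be the half-space $\R^n\times I_j$.

\begin{lemma}\label{lem:cap}
If $\M_s$ misses $K_j(s)$, then $\M_t$ misses $K_j(t)$ for all $t\in[s,t_0]$.
\end{lemma}
\begin{proof}
For the half-spaces, compare with shrinking balls. Otherwise, write $v=v_j$ and $\zeta=z-z_j$. Adjoin $E_*$ to $E_j$, with $b_{j,e}=-R$ for $e\in E_*$, and let $\Psi$ be the resulting soft maximum. Put $\phi:=\Psi-v^{-1}\log\cos v\zeta$. The compact sets $\{\phi\le0\}$ exhaust $K_j(t)$ as $R\to\infty$. Since $\phi$ is convex and is negative somewhere, $D\phi\ne0$ on $\{\phi=0\}$. So it suffices to show that $\phi_t>\F[\phi]$ there.

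Let $w_{ee'}$ be the weight of $\gamma(\ell_{j,e}+\ell_{j,e'})$, let $w_*>0$ be the sum of these weights, and put $p:=|D\Psi|\le1$. Then $\phi_t=v+(2\gamma-1)vw_*$, while
\[
\F[\phi]\le\Delta\Psi+\frac{vp^2\sec^2v\zeta}{p^2+\tan^2v\zeta}\le\Delta\Psi+v-v(1-p^2)\sin^2v\zeta\,.
\]
If $\cos v\zeta<\frac12$, then the first inequality in \eqref{eq:soft} gives $\F[\phi]\le v<\phi_t$.

Suppose that $\cos v\zeta\ge\frac12$. On $\{\phi=0\}$ we have $\ell_{j,e}\le\Psi\le0$ and $\ee^{-\lambda\Psi}\le2$. Since $\gamma\le1$, it follows that $w_ew_{e'}\le\ee^{-\lambda\Psi}w_{ee'}\le2w_{ee'}$. The second inequality in \eqref{eq:soft} now gives $\Delta\Psi\le8\lambda w_*<(2\gamma-1)vw_*$, which proves the claim.
\end{proof}

To stop an edge from receding too slowly, we push it with a column of the opposite phase whose ends are buried in the neighbouring caps. Given $\delta>0$, set
\[
\tilde v:=\frac{\pi}{|I_j|+4\delta}\,,\qquad\rho(z):=-\tilde v^{-1}\log\cos\tilde v(z-z_j)\,.
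\]
Note that $\rho(z)$ is nondecreasing in $\tilde v$. The \emph{neck} over a closed convex set $B\subset\R^n$ is
\[
\big\{(x,z):\ |z-z_j|\le\tfrac12|I_j|+\delta,\ \dist(x,B)\le\rho(z)\big\}\,.
\]
Its \emph{ends} are its intersections with $\{z=c_{j-1}-\delta\}$ and $\{z=c_j+\delta\}$.

\begin{lemma}\label{lem:neck}
Let $\delta(t)$ be smooth and nondecreasing. Let $B_t$ be a smooth family of compact convex bodies whose outward normal speed $V$ and mean curvature $H$ satisfy $V+H<\tilde v$. If $\M$ misses the neck over $B_s$ at time $s$, and misses the ends of the necks at all times, then it misses the necks at all times.
\end{lemma}
\begin{proof}
Let $d$ be the signed distance to $\partial B_t$, positive outside. Near a first point of contact, the neck is $\{\phi\le0\}$ with $\phi:=d-\rho$. Evaluate $V$ and $H$ at the nearest point of $\partial B_t$. Then $\phi_t\ge-V$, while $\F[\phi]=\Delta d-\tilde v\le H-\tilde v$ by convexity. This contradicts the avoidance principle.
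\end{proof}

Now fix $j$ and $e\in E_j$, and take
\[
\delta(t):=\ee^{\kappa t}\,,\qquad\kappa:=\frac{\eta v_*}{8}\,,\qquad\sigma(t):=2\int_{-\infty}^t(v_j-\tilde v)\,.
\]
Observe that $0<\sigma\le C\ee^{\kappa t}$. Let $B_t$ be the set on which the soft maximum of the functions
\begin{equation}\label{eq:walls}
\ell_0:=\sigma-\ell_{j,e}\qquad\text{and}\qquad e'\cdot x+(v_i-\eta)t\quad(i=j\pm1,\ e'\in E_i)
\end{equation}
is nonpositive, where $E_0=E_{m+1}=\emptyset$. Let $N_{j,e}(t)$ be the interior of the neck over $B_t$.

For $t\le t_0$ we have $\rho\le-\tilde v^{-1}\log\sin\tilde v\delta\le\eta|t|/4$. The functions \eqref{eq:walls} are $1$-Lipschitz in $x$ and nonpositive on $B_t$. Hence, on the closure of $N_{j,e}(t)$,
\begin{equation}\label{eq:location}
\ell_{j,e}\ge-\rho\ge\frac{\eta t}4\qquad\text{and}\qquad\ell_{i,e'}\le\frac{\eta t}2\quad(i=j\pm1,\ e'\in E_i)\,.
\end{equation}
For $k\in\{0,1\}$, let $U^k(t)$ be the union of the caps $K_j(t)$ with $j\equiv k$ and the necks $N_{j,e}(t)$ with $j\not\equiv k$ modulo two.

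\begin{lemma}\label{lem:fit}
For $t\le t_0$, the ends of $N_{j,e}(t)$ lie in $K_{j\pm1}(t)$, and $U^0(t)\cap U^1(t)=\emptyset$. Moreover, \emph{(b)} and \emph{(c)} hold with $U^k$ in place of $\Omega^k$.
\end{lemma}
\begin{proof}
There is nothing to prove for an end which lies in a half-space. On an end which lies in the $i$-th slab, \eqref{eq:capsize} and \eqref{eq:location} give $\Psi_i\le\eta t/2+C$, whereas
\[
v_i^{-1}\log\cos v_i(z-z_i)=v_i^{-1}\log\sin v_i\delta\ge\eta t/8-C\,.
\]
This proves the first claim.

Since $\tilde v<v_j$, the first inequality in \eqref{eq:location} shows that $N_{j,e}$ misses $G_{j,e}$, and hence $K_j$. Necks of adjacent slabs are disjoint, also by \eqref{eq:location}. As $\delta$ is small, no other two sets of opposite parity can meet.

Property (b) follows from \eqref{eq:capsize}. For (c), keep $x+v_jte$ bounded and let $t\to-\infty$. Then $\ell_{j,e'}\to-\infty$ for $e'\ne e$, so $\Psi_j-\ell_{j,e}\to0$. This gives the first half of (c). By \eqref{eq:eta}, $\Psi_{j\pm1}\to-\infty$, and so does each function in \eqref{eq:walls} other than $\ell_0$. Thus $B_t+v_jte$ converges to $\{\ell_{j,e}(\cdot,0)\ge0\}$. Since $\tilde v\to v_j$, the neck eventually covers the part of a given compact set outside $\overline{G_{j,e}(0)}$ which lies between the heights of its ends. The caps $K_{j\pm1}$, which are convex and contain those ends, cover the rest.
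\end{proof}

We can now trap the flow.

\begin{theorem}\label{thm:trap}
If $\M_s$ misses $U^0(s)\cup U^1(s)$, then $\M_t$ misses $U^0(t)\cup U^1(t)$ for all $t\in[s,t_0]$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:cap}, only the necks need to be considered. Adjoin to \eqref{eq:walls} the functions $e'\cdot x+(v_j+\eta)t-R$, $e'\in E_*$, and let $\Psi$ be the soft maximum. The compact convex sets $B^R_t:=\{\Psi\le0\}$ exhaust the interior of $B_t$ as $R\to\infty$. For large $R$, they are smooth bodies, because $\Psi$ is negative somewhere.

Each function $\xi_a\cdot x+\beta_a$ other than $\ell_0$ satisfies $\beta_a'-\tilde v\,e\cdot\xi_a\ge\eta$, by \eqref{eq:eta}. Let $w_0$ be the weight of $\ell_0$. Using \eqref{eq:soft}, we obtain
\begin{align*}
\Psi_t+\tilde v|D\Psi|&\ge\Psi_t-\tilde v\,e\cdot D\Psi\\
&\ge w_0(\sigma'-v_j+\tilde v)+\eta(1-w_0)>4\lambda(1-w_0)\ge\Delta\Psi\,.
\end{align*}
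On $\partial B^R_t$ we have $V=-\Psi_t/|D\Psi|$ and $H\le\Delta\Psi/|D\Psi|$, so $V+H<\tilde v$. By Lemma \ref{lem:fit}, the ends of the neck over $B^R_t$ lie in $K_{j\pm1}(t)$. The rest of it lies in $N_{j,e}(t)$. So Lemma \ref{lem:neck} applies, and the claim follows upon taking $R\to\infty$.
\end{proof}

\section{The general case}\label{sec:general}

We use three standard facts about Brakke flows.
\begin{itemize}
\item[--] Every smooth closed hypersurface is the initial value of a weak solution. Its support is the boundary of the spacetime track of the level set flow of the enclosed region \cite[Appendix B]{HW1}.
\item[--] Unit-regular integral Brakke flows with locally bounded mass subconverge to another such flow, and the supports converge locally in the Hausdorff sense after the initial time \cite{Il,SW,Wh}.
\item[--] This convergence is smooth wherever the limit is smooth and has multiplicity one \cite{SW,Wh}.
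\end{itemize}
Phases also pass to subsequential limits. Indeed, the complement of the limit support is covered by countably many balls, each of which eventually lies in a single phase.

Set $\varrho(X,t):=(-4\pi t)^{-n/2}\ee^{|X|^2/4t}$. For $s<t_0$, define
\[
A_s:=U^0(s)\cup\Big(\bigcup_{j\text{ even}}(\R^n\times I_j)\setminus U^1(s)\Big)\,.
\]

\begin{lemma}\label{lem:initial}
The boundary of $A_s$ misses $U^0(s)\cup U^1(s)$, and
\[
\lim_{s\to-\infty}\int\varrho(\cdot,s)\,|D\mathbf 1_{A_s}|=m+1\,.
\]
\end{lemma}
\begin{proof}
The first claim holds because the sets $U^k(s)$ are open and disjoint. A line parallel to a coordinate axis meets each cap and each neck in at most two intervals. So the perimeter of $A_s$ in any ball of radius $r$ is at most $Cr^n$, with $C$ independent of $s$. By \eqref{eq:location}, no neck meets $\{|x|\le v_*|s|/2\}$. In that region, $\partial A_s$ therefore consists of the $m+1$ hyperplanes $\{z=c_j\}$. The remainder contributes $o(1)$ to the integral.
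\end{proof}

\begin{lemma}\label{lem:ancient}
There is a weak solution on $(-\infty,t_0)$ such that $U^k(t)\subset\Omega^k_t$, and whose area measures $\mu_t$ satisfy $\int\varrho\,d\mu_t\le m+1$.
\end{lemma}
\begin{proof}
Let $\chi_l$ be a mollification of $\mathbf 1_{A_s}$ at scale $1/l$. Put
\begin{equation}\label{eq:approx}
\varphi_l:=\chi_l-q/l\,,\qquad q(X):=|X|^2\,.
\end{equation}
By the coarea formula, Sard's theorem and Lemma \ref{lem:initial}, for large $l$ there is a regular value $\theta_l\in(|s|^{-1},1-|s|^{-1})$ such that
\[
\int_{\{\varphi_l=\theta_l\}}\varrho(\cdot,s)\le m+1+o(1)\,,
\]
where $o(1)\to0$ as $s\to-\infty$. Start a weak solution at time $s$ from this closed hypersurface, with $\{\varphi_l>\theta_l\}$ in phase $0$. By the monotonicity formula \cite{Hu}, the bound persists for $s\le t<0$. In particular, the masses are locally bounded.

Let $l\to\infty$ along a subsequence, and let $\M$ be the limit of the supports. Comparison with small spheres shows that $\M_s\subset\partial A_s$. By Theorem \ref{thm:trap}, $\M$ misses $U^0\cup U^1$ until time $t_0$. Since $K_j(t)\subset K_j(s)$, each cap stays in its initial phase. Each neck is connected to the caps which contain its ends, and so lies in their phase. The claim follows by taking $s\to-\infty$ along a subsequence.
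\end{proof}

We can now prove the first part of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:general}
Any solution with the properties in Lemma \ref{lem:ancient} emerges from the configuration. Its rescalings converge smoothly to a hyperplane of multiplicity $m+1$, and its entropy is $m+1$.
\end{theorem}
\begin{proof}
Properties (b) and (c) follow from Lemma \ref{lem:fit}, and the support $\M$ lies in $\{c_0\le z\le c_m\}$. Let $h(x,t)$ be the least height of a point of $\M_t$ over $x$, truncated at $c_1$. By the avoidance principle, $h$ is a lower semicontinuous viscosity supersolution of graphical mean curvature flow. If $h=c_0$ at some point, then the strong maximum principle gives $h\equiv c_0$ at earlier times. This is impossible, since the necks $N_{1,e}$ cross $\{z=c_0\}$. The same argument applies at $c_m$, which proves (a).

By (b), for $t\ll0$ the hyperplanes $\{z=z_j\}$ divide the part of $\M_t$ in $\{|x|<v_*|t|/2\}$ into $m+1$ disjoint pieces. Each piece meets every vertical line in this region, since the phases alternate. So any blow-down of a piece is an integral Brakke flow whose support is $\{z=0\}$ at all negative times. By the constancy theorem, it is a positive integer multiple of this hyperplane at almost every time. The multiplicities sum to at most $m+1$, so each equals one, and the convergence is smooth.

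Finally, the local area bound for Brakke flows gives $\mu_t(B_r)\le C\mu_{-r^2}(B_{Cr})\le Cr^n$ whenever $r^2\ge|t|$. Hence the Gaussian area based at any spacetime point tends to $m+1$ as $t\to-\infty$. By monotonicity, the entropy is $m+1$.
\end{proof}

\section{The graphical case}\label{sec:graph}

Assume now that \eqref{eq:graph} holds. Write $X=Y+r\omega$ with $Y\perp\omega$, and let $D:=\{Y\perp\omega:\ c_0<z<c_m\}$.

\begin{lemma}\label{lem:height}
The function $\mathbf 1_{A_s}$ is nonincreasing in $r$. For each compact set $Z\subset D\times(-\infty,t_0)$, there is a constant $C$ such that
\[
Y-C\omega\in U^0(t)\quad\text{and}\quad Y+C\omega\in U^1(t)\quad\text{for all }(Y,t)\in Z\,.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:graph}, every affine function used to define a cap or neck of $U^0$ is strictly increasing in $r$. Those used for $U^1$ are strictly decreasing. This proves the first claim.

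It also shows that $Y+r\omega\in U^0(t)$ for $r\ll0$, locally uniformly in $(Y,t)$, in two cases: if $z\in I_j$ with $j$ even, by means of the cap, and if $\dist(z,I_j)<\delta(t)$ with $j$ odd, by means of a neck. These cases cover $(c_0,c_m)$. The argument for $U^1$ is the same.
\end{proof}

The next result completes the proof of Theorem \ref{thm:main}.

\begin{theorem}
The solution in Lemma \ref{lem:ancient} can be chosen so that its timeslices are smooth, properly embedded graphs over $D$.
\end{theorem}
\begin{proof}
Repeat the construction with $q(X):=X\cdot\omega$ in \eqref{eq:approx}. By Lemma \ref{lem:height}, $\partial_r\varphi_l\le-1/l$. So $\{\varphi_l=\theta_l\}$ is a smooth entire graph of bounded slope over $\omega^\perp$. It evolves through such graphs for all time \cite{EH}, and the monotonicity formula applies to this flow. We use it as the approximating solution, with phase $0$ below the graph. The rest of the proof of Lemma \ref{lem:ancient} is unchanged.

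The ancient solution is now the limit of a diagonal sequence of smooth graphs $r=f_i(Y,t)$. By Lemma \ref{lem:height}, the $f_i$ are eventually bounded on each compact subset of $D\times(-\infty,t_0)$. A local height bound for graphical mean curvature flow gives interior bounds for the gradient \cite{CM} and then for all derivatives \cite{EH}. So a subsequence converges smoothly to a solution $f$ on $D\times(-\infty,t_0)$.

By (a), the support of the limit lies over $D$. It therefore coincides with the graph of $f$. Since the support is closed, this graph is properly embedded.
\end{proof}

\section{The angle condition}\label{sec:angle}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
If the widths are equal, then \eqref{eq:angle} says that $E_j\cap E_{j+1}=\emptyset$. This is sufficient by Theorem \ref{thm:main}. It is also necessary: if $e\in E_j\cap E_{j+1}$, then (c) would assign both phases to the points of the $(j+1)$-st slab which lie outside $\overline{G_{j+1,e}(0)}$.

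Now let $m=2$. After a reflection, we may assume that $v_1\le v_2$. Suppose that a solution emerges from a configuration with $v_2\,e\cdot e'>v_1$, where $e\in E_1$ and $e'\in E_2$. We will show that the slower edge removes the first layer before the faster edge arrives.

Choose $v'<v_2$ and a closed ball $P$, of radius $r_0$ and centred at $v'e'$, such that $P\subset\{y:|y|<v_2,\ e\cdot y>v_1\}$. For $\Lambda$ large,
\begin{equation}\label{eq:slow}
|\Lambda v_1e-y|<(\Lambda-1)v_1\quad\text{for all }y\in P\,.
\end{equation}

\begin{claim}\label{claim:hole}
For large $T$, we have $TP\times(-\infty,c_1]\subset\Omega^0_{-T}$.
\end{claim}
\begin{proof}[Proof of the claim]
Let $y\in P$. Move a ball $B_t\subset\R^n$ of radius $r_1$ with constant velocity, from the centre $(\Lambda Tv_1+r_2)e$ at time $-\Lambda T$ to the centre $Ty$ at time $-T$. By \eqref{eq:slow}, its speed is at most $v_1-\epsilon$ for large $T$, where $\epsilon>0$ is independent of $y$, $r_1$ and $r_2$.

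Consider the neck over $B_t$ in the first slab. Fix $\delta$ small and $r_1$ large, so that $V+H<\tilde v$. Then fix $r_2$ so large that the neck at time $-\Lambda T$ misses $\overline{G_{1,e}(-\Lambda T)}$. By (c), this initial neck lies in $\Omega^0$ for large $T$. The lower ends lie in $\Omega^0$ by (a). The necks stay in a cone $\{|x|\le v|t|\}$ with $v<v_2$, so the upper ends lie in $\Omega^0$ by (b). The claim now follows from Lemma \ref{lem:neck}.
\end{proof}

Put $\alpha:=|I_1|/(Tr_0)^2$ and
\[
\phi:=z-c_1+\alpha\big(|x-Tv'e'|^2+(2n+1)(t+T)\big)\,.
\]
Then $\phi_t>\F[\phi]$. By Claim \ref{claim:hole}, the compact set $\{\phi\le0,\ z\ge c_0\}$ lies in $\Omega^0$ at time $-T$. By (a) and the avoidance principle, it remains there. At the time $t=-Tv'/v_2$, it contains the point $(-v_2te',z_1)$, provided $T$ is large. But (c), applied to $e'\in E_2$, places this point in $\Omega^1$. This contradiction completes the proof.
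\end{proof}

\section{The collapsing limit}\label{sec:limit}

We first give a meaning to \eqref{eq:crystal}. A bounded upper semicontinuous function $U$ is a \emph{subsolution} if the following hold for every smooth $\phi(x,t)$ and every point $(x_0,z_0,t_0)$ with $t_0>0$. Derivatives of $\phi$ are evaluated at $(x_0,t_0)$.
\begin{itemize}
\item[(S1)] If $U-\phi-\psi(z)$ has a local maximum at the point, where $\psi$ is smooth and $\psi'(z_0)\ne0$, then $\phi_t\le0$.
\item[(S2)] Let $a<z_0<b$ and let $Q$ be a compact neighbourhood of $(x_0,t_0)$. Suppose that $U-\phi$ attains its maximum over $Q\times[a,b]$ at the point. If $k\in\{0,1,2\}$ of the two faces $Q\times\{a\}$ and $Q\times\{b\}$ contain no maximum point, then
\[
\phi_t\le(1-k)\,\frac{\pi}{b-a}\,|D\phi|\,.
\]
\end{itemize}
We call $U$ a \emph{supersolution} if $-U$ is a subsolution, and a \emph{solution} if it is both. Geometrically, a protruding vertical wall of height $h$ recedes with speed $\pi/h$, a recessed one advances with that speed, and steps and slanted walls are at rest.

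Put $U^\epsilon(x,z,t):=u^\epsilon(x,\epsilon z,\epsilon t)$, where $u^\epsilon$ is the viscosity solution of $u_t=\F[u]$ \cite{CGG,ES}. These functions are bounded by $\sup|u_0|$. By comparison with hyperplanes, they vanish outside a fixed cube. Following Barles and Perthame \cite{BP}, let $\overline U$ and $\underline U$ be their upper and lower half-relaxed limits. Thus $\overline U(X,t)$ is the upper limit of $U^\epsilon(X',t')$ as $(X',t',\epsilon)\to(X,t,0)$.

At a local maximum of $U^\epsilon-\phi(x,t)-\psi(z)$ with $t>0$, the level set equation gives
\begin{equation}\label{eq:visc}
\phi_t\le C\epsilon|D^2\phi|+\frac{\tau\psi''}{\epsilon}\,,\qquad\tau:=\frac{\epsilon^2|D\phi|^2}{\epsilon^2|D\phi|^2+\psi'^2}\,.
\end{equation}
If the denominator vanishes, this holds for some $\tau\in[0,1]$. We perturb the test functions, in the manner of \cite{Ev}, by flattened Grim Reapers. For $p,\Lambda>0$, set
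\[
\psi_\epsilon(z):=-\frac{\epsilon p}{\Lambda}\log\cos\Lambda(z-c)\,.
\]
For $\psi=\pm\psi_\epsilon$, the last term in \eqref{eq:visc} is $\pm p\Lambda\vartheta$, where
\begin{equation}\label{eq:ratio}
\vartheta=\frac{|D\phi|^2\sec^2\Lambda(z-c)}{|D\phi|^2+p^2\tan^2\Lambda(z-c)}\quad\text{lies between $1$ and }\frac{|D\phi|^2}{p^2}\,.
\end{equation}
The same bounds hold for $\vartheta=\tau$ when the denominator vanishes.

\begin{lemma}\label{lem:stable}
The function $\overline U$ is a subsolution and $\underline U$ is a supersolution. Both equal $u_0$ at time zero.
\end{lemma}
\begin{proof}
By symmetry, it suffices to show that $\overline U$ is a subsolution with $\overline U(\cdot,0)\le u_0$.

In (S1), we may assume that the maximum is strict. Along a sequence $\epsilon\to0$, the function $U^\epsilon-\phi-\psi$ then has local maxima converging to the given point. There $\tau=O(\epsilon^2)$, so \eqref{eq:visc} gives $\phi_t\le0$.

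In (S2), add $|x-x_0|^2+(t-t_0)^2$ to $\phi$. Suppose first that $p:=|D\phi(x_0,t_0)|>0$. Choose $\psi$ as follows.
\begin{itemize}
\item[--] If $k=0$, take $\psi=\psi_\epsilon$, with $c=\frac{a+b}2$ and $\Lambda=\frac\pi{b-a}$.
\item[--] If $k=1$, and $Q\times\{a\}$, say, contains no maximum point, take $\psi=\psi_\epsilon$, with $\Lambda$ small and $c=b-\frac\pi{2\Lambda}$.
\item[--] If $k=2$, take $\psi=-\psi_\epsilon$, with $c=\frac{a+b}2$ and $\Lambda<\frac\pi{b-a}$.
\end{itemize}
In each case, $\psi\to0$ near $z_0$ and $\psi\ge-o(1)$ on $[a,b]$. So, along a suitable sequence, the maximum points of $U^\epsilon-\phi-\psi$ on $Q\times[a,b]$ converge to a maximum point of $\overline U-\phi$, which lies over $(x_0,t_0)$. They eventually lie on neither face, since on each face either $\psi=+\infty$ or $\overline U-\phi$ has no maximum point. By \eqref{eq:visc} and \eqref{eq:ratio}, we obtain $\phi_t\le p\Lambda$ for $k\le1$ and $\phi_t\le-p\Lambda$ for $k=2$. The required inequality follows upon taking $\Lambda\to0$ if $k=1$, and $\Lambda\to\frac\pi{b-a}$ if $k=2$.

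If $D\phi(x_0,t_0)=0$, use the first choice of $\psi$ with any $p>0$. This gives $\phi_t\le p\Lambda$, and hence $\phi_t\le0$.

It remains to consider time zero. Fix $X_0=(x_0,z_0)$ and $\beta>0$. Choose $r$ so that $u_0\le u_0(X_0)+\beta$ when $|x-x_0|,|z-z_0|\le r$. Take $p>2\sup|u_0|/r$, $\Lambda=\frac\pi{2r}$, $c=z_0$ and
\[
\phi:=u_0(X_0)+\beta+\sqrt{\beta^2+p^2|x-x_0|^2}+(p\Lambda+1)t\,.
\]
On $\{|z-z_0|<r\}$, the function $U^\epsilon-\phi-\psi_\epsilon$ is negative at time zero and attains its supremum. Since $|D\phi|\le p$, \eqref{eq:visc} and \eqref{eq:ratio} exclude a maximum at a positive time when $\epsilon$ is small. Hence $U^\epsilon\le\phi+\psi_\epsilon$, and so $\overline U(X_0,0)\le u_0(X_0)+2\beta$.
\end{proof}

The comparison principle uses the flattening argument of M.-H.~Giga and Y.~Giga \cite{GG} (see also \cite{GP}).

\begin{lemma}\label{lem:comparison}
Let $U$ be a subsolution and $W$ a supersolution, both vanishing outside a fixed bounded subset of $\R^{n+1}$. If $U\le W$ at time zero, then $U\le W$.
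\end{lemma}
\begin{proof}
If not, then there are $T,\beta>0$ such that $\sup_{t<T}\big(U-W-\frac{2\beta}{T-t}\big)>0$. For small $\gamma>0$, set
\[
\phi:=\frac{|x-y|^2+(t-s)^2}{\gamma}+\frac\beta{T-t}+\frac\beta{T-s}\,,\qquad\Phi:=U(x,z,t)-W(y,z',s)-\phi\,.
\]
Note that $\phi_t+\phi_s>0$ and $|D_x\phi|=|D_y\phi|$. Let $g(h)$ be the supremum of $\Phi$ over $\{z-z'=h\}$.

For $|\xi|\le\gamma$, the function $\Phi-(z-z'-\xi)^2/\gamma$ attains a maximum, which is bounded below by a positive constant independent of $\gamma$ and $\xi$. By semicontinuity and the ordering at time zero, we can fix $\gamma$ so small that all maximum points have $t,s>0$. If $z-z'\ne\xi$ at such a point, then (S1), applied to $U$ and $-W$, gives $\phi_t+\phi_s\le0$. So $z-z'=\xi$, and therefore
\[
g(h)\le g(\xi)+(h-\xi)^2/\gamma\quad\text{for all }h,\xi\in[-\gamma,\gamma]\,.
\]
It follows that $g$ is constant on $[-\gamma,\gamma]$.

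Let $(x_0,z_0,t_0)$ and $(y_0,z_0,s_0)$ form a maximum point for $\xi=0$. Choose compact neighbourhoods $Q_1$ of $(x_0,t_0)$ and $Q_2$ of $(y_0,s_0)$. By Taylor's theorem, there are smooth functions $\phi^1(x,t)$ and $\phi^2(y,s)$ such that $\phi\le\phi^1+\phi^2$ on $Q_1\times Q_2$, with equality at $(x_0,t_0,y_0,s_0)$. Define
\begin{align*}
A_1(z)&:=\max_{Q_1}\big(U(\cdot,z,\cdot)-\phi^1\big)-(U-\phi^1)(x_0,z_0,t_0)\,,\\
A_2(z)&:=\max_{Q_2}\big(-W(\cdot,z,\cdot)-\phi^2\big)-(-W-\phi^2)(y_0,z_0,s_0)\,.
\end{align*}
Since $g$ is constant on $[-\gamma,\gamma]$,
\begin{equation}\label{eq:flat}
A_1(z)+A_2(z')\le0\quad\text{whenever }|z-z'|\le\gamma\,.
\end{equation}
As $A_i(z_0)\ge0$, both functions vanish at $z_0$, and both are nonpositive on $[z_0-\gamma,z_0+\gamma]$. Let $(a_*,b_*)$ be the largest open interval about $z_0$ on which both are nonpositive. For any $a_*<a<z_0<b<b_*$, apply (S2) to $U$ and to $-W$. Adding the results gives
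\[
0<\phi_t+\phi_s\le(2-k_1-k_2)\,\frac{\pi}{b-a}\,|D_x\phi|\,,
\]
where $k_i$ is the number of endpoints of $[a,b]$ at which $A_i<0$.

If $(a_*,b_*)$ is unbounded, this fails for large $b-a$. Otherwise, take $a=a_*+\gamma/2$ and $b=b_*-\gamma/2$. Within distance $\gamma$ of $b$, one of the two functions takes a positive value. By \eqref{eq:flat}, the other is negative at $b$. The same holds at $a$. So $k_1+k_2\ge2$, which is again a contradiction.
\end{proof}

We can now identify the limit.

\begin{proof}[Proof of Theorem \ref{thm:limit}]
By Lemmas \ref{lem:stable} and \ref{lem:comparison}, $\overline U\le\underline U$. So the two functions coincide, and $U^\epsilon$ converges locally uniformly to a continuous solution with initial value $u_0$. Uniqueness follows from Lemma \ref{lem:comparison}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AY} S.~Angenent and Q.~You, \emph{Ancient solutions to curve shortening with finite total curvature}, Trans. Amer. Math. Soc. 374 (2021).

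\bibitem{BL} R.~Bamler and Y.~Lai, \emph{Classification of ancient cylindrical mean curvature flows and the mean convex neighborhood conjecture}, arXiv:2512.24524.

\bibitem{BP} G.~Barles and B.~Perthame, \emph{Exit time problems in optimal control and vanishing viscosity method}, SIAM J. Control Optim. 26 (1988).

\bibitem{BLT1} T.~Bourni, M.~Langford and G.~Tinaglia, \emph{Convex ancient solutions to curve shortening flow}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem{BLT3} T.~Bourni, M.~Langford and G.~Tinaglia, \emph{Collapsing ancient solutions of mean curvature flow}, J. Differential Geom. 119 (2021).

\bibitem{BLT2} T.~Bourni, M.~Langford and G.~Tinaglia, \emph{Ancient mean curvature flows out of polytopes}, Geom. Topol. 26 (2022).

\bibitem{CMNP} A.~Chambolle, M.~Morini, M.~Novaga and M.~Ponsiglione, \emph{Generalized crystalline evolutions as limits of flows with smooth anisotropies}, Anal. PDE 12 (2019).

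\bibitem{CGG} Y.-G.~Chen, Y.~Giga and S.~Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. 33 (1991).

\bibitem{CSSZ} K.~Choi, D.-H.~Seo, W.-B.~Su and K.-W.~Zhao, \emph{Classification of ancient finite-entropy curve shortening flows}, arXiv:2603.09112.

\bibitem{CM} T.~Colding and W.~Minicozzi, \emph{Sharp estimates for mean curvature flow of graphs}, J. Reine Angew. Math. 574 (2004).

\bibitem{DHS} P.~Daskalopoulos, R.~Hamilton and N.~\v Se\v sum, \emph{Classification of compact ancient solutions to the curve shortening flow}, J. Differential Geom. 84 (2010).

\bibitem{EH} K.~Ecker and G.~Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991).

\bibitem{Ev} L.~C.~Evans, \emph{The perturbed test function method for viscosity solutions of nonlinear PDE}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989).

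\bibitem{ES} L.~C.~Evans and J.~Spruck, \emph{Motion of level sets by mean curvature. I}, J. Differential Geom. 33 (1991).

\bibitem{GG} M.-H.~Giga and Y.~Giga, \emph{Generalized motion by nonlocal curvature in the plane}, Arch. Ration. Mech. Anal. 159 (2001).

\bibitem{GP} Y.~Giga and N.~Po\v z\'ar, \emph{A level set crystalline mean curvature flow of surfaces}, Adv. Differential Equations 21 (2016).

\bibitem{HW1} O.~Hershkovits and B.~White, \emph{Nonfattening of mean curvature flow at singularities of mean convex type}, Comm. Pure Appl. Math. 73 (2020).

\bibitem{HW2} O.~Hershkovits and B.~White, \emph{Avoidance for set-theoretic solutions of mean-curvature-type flows}, Comm. Anal. Geom. 31 (2023).

\bibitem{HMW} D.~Hoffman, F.~Mart\'in and B.~White, \emph{Scherk-like translators for mean curvature flow}, J. Differential Geom. 122 (2022).

\bibitem{Hu} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).

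\bibitem{HS} G.~Huisken and C.~Sinestrari, \emph{Convex ancient solutions of the mean curvature flow}, J. Differential Geom. 101 (2015).

\bibitem{Il} T.~Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).

\bibitem{MRR} R.~Monneau, J.-M.~Roquejoffre and V.~Roussier-Michon, \emph{Travelling graphs for the forced mean curvature motion in an arbitrary space dimension}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem{MY} A.~Mramor and L.~Yudowitz, \emph{An ancient stacked pancake solution to mean curvature flow}, arXiv:2509.26515.

\bibitem{SW} F.~Schulze and B.~White, \emph{A local regularity theorem for mean curvature flow with triple edges}, J. Reine Angew. Math. 758 (2020).

\bibitem{Wa} X.-J.~Wang, \emph{Convex solutions to the mean curvature flow}, Ann. of Math. 173 (2011).

\bibitem{Wh} B.~White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).

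\end{thebibliography}

\end{document}
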